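\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\G}{\mathrm{G}_2}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\bR}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\pt}{\partial}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
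\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Long time existence and singularities with bounded torsion\\ for the Ricci-harmonic flow of $\G$-structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study which bounds allow the Ricci-harmonic flow of $\G$-structures on a closed manifold to be continued. We prove that the metric alone detects a finite singular time $\tau$: along a sequence of times its velocity is at least $\varepsilon/(\tau-t)$, with $\varepsilon>0$ universal. We then show that this rate is optimal, and that neither a curvature bound nor a torsion bound suffices for continuation. There is a flat solution with a finite time singularity. Moreover, every closed manifold with a $\G$-structure carries solutions whose torsion and scalar curvature stay bounded while the curvature blows up like $(\tau-t)^{-2m}$, for any integer $m\ge1$. These singularities are modelled on the Bryant--Salamon manifold $S^3\times\bR^4$. The construction also gives closed Ricci flows with bounded scalar curvature and a finite time singularity in every dimension $n\geq7$.
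\end{abstract}

\tableofcontents

\section{Introduction}

A first step in understanding a geometric flow is to find the quantities which must blow up at a finite time singularity. For the Ricci flow on a closed manifold, \v{S}e\v{s}um \cite{Se} proved that the Ricci curvature is one of them, and rates were obtained by Wang \cite{Wa} and Kotschwar--Munteanu--Wang \cite{KMW}. The corresponding problem for the scalar curvature is the subject of two recent preprints. According to these, a scalar curvature bound suffices for continuation in dimension four \cite{OA2}, but fails to do so on $S^2\times S^{q+1}$ for some sufficiently large $q\ge10$ \cite{OA1}.

\medskip
For flows of $\G$-structures the torsion $T$ is a natural substitute for the scalar curvature. Lotay--Wei \cite{LW} proved the analog of \v{S}e\v{s}um's theorem for the Laplacian flow and asked whether bounded torsion is enough. Flows with bounded torsion have since been studied by Chen \cite{Ch} and He--Yan \cite{HY}, among others. This paper is about the following flow, introduced by Dwivedi \cite{Dw}.

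\begin{definition}
A family $\vp(t)$ of $\G$-structures is a \emph{Ricci-harmonic flow} if
\begin{equation}\label{RHF}
\pt_t\vp=\left(-\Ric+3T^tT-|T|^2g\right)\diamond\vp+\Div T\lrcorner\psi. \tag{RHF}
\end{equation}
\end{definition}

On a closed manifold a solution extends past a finite time $\tau$ if the whole right hand side of \eqref{RHF} stays bounded \cite[Thm.~5.9]{Dw}. It also extends if $g(t)$ is uniformly continuous and a certain combination of $R$, $T$ and $\nabla T$ stays bounded \cite[Thm.~5.7]{Dw}. Chen's results \cite[Thms.~5.2, 5.3]{Ch} apply to \eqref{RHF} as well. They show that $\sup(|\Ric|+|T|^2)$ is not integrable up to a singular time, and that $\limsup(\tau-t)\sup(|\Ric|+|T|^2)>0$ provided $\int^\tau(\tau-t)\sup|T|^4dt<\infty$. Explicit singular solutions were found by Dwivedi--Singhal \cite{DS}.

\medskip
In \S\ref{sec:lte} we remove all the assumptions on the torsion from these criteria. Theorem~\ref{thm:lte} shows that uniform continuity of $g(t)$ is enough for continuation, and that at every finite singular time
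\begin{equation}\label{gap}
\limsup_{t\nearrow\tau}\ (\tau-t)\sup_M|\pt_tg|\geq\varepsilon_0
\end{equation}
for a universal $\varepsilon_0>0$. One would like to go further and assume a bound only on the curvature, or only on the torsion. Both statements are false. The first is disproved in Proposition~\ref{prop:flat} by a flat solution on the torus.

\medskip
The second is disproved by our main result, Theorem~\ref{thm:main}, whose proof occupies \S\ref{sec:sing}--\ref{sec:proof}. On every closed manifold with a $\G$-structure, and for every integer $m\geq1$, we construct a solution of \eqref{RHF} with
\[
|T|+|R|\leq C,\qquad |\Ric|+|\nabla T|\leq\frac{C}{\tau-t},\qquad \sup_M|\Rm|\asymp(\tau-t)^{-2m}.
\]
In particular the rate in \eqref{gap} is optimal even when the torsion is bounded. The construction does not depend on the coefficients of the quadratic torsion terms in \eqref{RHF}. Setting them to zero gives singular Ricci flows with bounded scalar curvature in all dimensions $n\ge7$ (Corollary~\ref{cor:RF}), which improves on \cite{OA1}. Some remaining problems are listed in \S\ref{sec:questions}.

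\medskip
The singularity is a Bryant--Salamon manifold which shrinks to its asymptotic cone. To leading order the cube of its scale is the boundary value of a solution of the heat equation on a half-line, and we take this solution to be a polynomial. Singularities which form at a stationary cone along a decaying mode go back to Vel\'azquez \cite{Ve}, and for the Ricci flow to Stolarski \cite{St1}, whose solutions are the ones used in \cite{OA1}. Our matching resembles that for the three dimensional critical heat equation \cite{FHV,dP}, where the scaling mode also fails to be in $L^2$. As in \cite{St2}, finitely many modes of the initial data are chosen using a Gaussian weighted space. As in \cite{OA1}, the scalar curvature is bounded at the end by a barrier. What is special to $\G$-geometry is that the linearized flow is the heat equation on $3$-forms. This lets us control the error terms without symmetry assumptions.

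\section{Preliminaries}\label{sec:prelims}

\subsection{The flow and its linearization}
We use the conventions of \cite[\S2]{Dw}. Thus $\psi=*\vp$, $\nabla_m\vp_{ijk}=T_{mp}\psi_{pijk}$, $(T^tT)_{ij}=T_{pi}T_{pj}$, $(\Div T)_j=\nabla_iT_{ij}$, and $S\diamond$ is the action of a $2$-tensor $S$ on forms as a derivation. Every variation of $\vp$ has the form $S\diamond\vp+Y\lrcorner\psi$ with $S$ symmetric, and it induces the variation $2S$ of $g$. When $T=0$ we have \cite[(2.11), (4.1)]{Dw}
\begin{equation}\label{var}
\dot T_{ij}=\nabla_mS_{ni}\vp_{mnj}+\nabla_iY_j,\qquad
\cL_W\vp=\tfrac12\cL_Wg\diamond\vp-\tfrac12\curl W\lrcorner\psi,
\end{equation}
where $(\curl W)_j=\nabla_mW_n\vp_{mnj}$. We write $\Delta$ for the Lichnerowicz Laplacian with the analyst's sign, so $\Delta=-(dd^*+d^*d)$ on forms. When $T=0$ it commutes with the parallel maps $S\mapsto S\diamond\vp$ and $Y\mapsto Y\lrcorner\psi$.

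For constants $a_1,a_2$ consider the more general flow
\begin{equation}\label{flow}
\pt_t\vp=P(\vp):=(-\Ric+Q)\diamond\vp+\Div T\lrcorner\psi,\qquad Q=a_1T^tT+a_2|T|^2g .
\end{equation}
Given a background structure $\bar\vp$, let $W^k=g^{ij}(\Gamma^k_{ij}-\bar\Gamma^k_{ij})$ be DeTurck's vector field.

\begin{lemma}\label{lem:lin}
If $\bar\vp$ is torsion-free, the linearization of $\vp\mapsto P(\vp)+\cL_W\vp$ at $\bar\vp$ is $\Delta$. For arbitrary $\bar\vp$ it differs from $\Delta$ by a first order operator.
\end{lemma}
\begin{proof}
Let $\bar\vp$ be torsion-free. Then $\dot W=2\Div S-\nabla\tr S$, and the variation of $-\Ric+\frac12\cL_Wg$ is $\Delta S$, as for the Ricci flow. By \eqref{var}, $\Div\dot T=\curl\Div S+\Delta Y$. Here the curvature terms vanish because of $\Ric=0$, $R_{ipmn}\vp_{mnj}=0$ and the first Bianchi identity. As $\frac12\curl\dot W=\curl\Div S$, the linearization is $\Delta S\diamond\vp+\Delta Y\lrcorner\psi$. The second statement follows because the principal symbol at a point depends only on the value of $\bar\vp$ there.
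\end{proof}

\subsection{The Bryant--Salamon manifold}
Let $X=S^3\times\bR^4$. The complement of the zero section is $(1,\infty)\times\mathrm{SU}(2)^2$. Let $x$ be the first coordinate and $D=1-x^{-3}$. Let $e_i,e_i'$ be left invariant coframes on the two factors, with $de_1=-e_2\wedge e_3$ and so on. The metric
\[
g_1=D^{-1}dx^2+g_-+g_+,\qquad g_-=\frac{x^2}{12}\sum(e_i-e_i')^2,\qquad g_+=\frac{x^2D}{36}\sum(e_i+e_i')^2
\]
extends to a complete, non-flat metric on $X$, induced by a torsion-free $\G$-structure $\vp_1$ (\cite{BS}; see \cite{BGGG} for these coordinates). The function $x\geq1$ is smooth on $X$. Replacing $D$ by $1$ gives the asymptotic cone. We write $S=O(x^a)$ if $|\nabla^jS|\leq C_jx^{a-j}$ at infinity for all $j$. Then $\Rm=O(x^{-2})$, and the injectivity radius is at least $cx$. On functions of $x$,
\begin{equation}\label{radial}
\Delta\phi=D\phi''+6x^{-1}\phi'.
\end{equation}
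The left translations, the diagonal right translations and the exchange of the two factors generate a compact group $G$ of isometries. The $G$-invariant symmetric $2$-tensors are the combinations, with coefficients depending on $x$, of
\[
g_1,\qquad \kappa=g_--g_+,\qquad \vartheta=7D^{-1}dx^2-g_1 .
\]
These three tensors are parallel along radial geodesics. We need two standard facts.
\begin{itemize}
\item[(F1)] On an asymptotically conical $n$-manifold the space of $L^2$ harmonic $p$-forms is isomorphic to $H^p_c$ for $p<n/2$ \cite[Thm.~1A]{HHM}. Since $H^p_c(X)=0$ for $p\leq3$, the manifold $X$ has no nonzero $L^2$ harmonic forms in any degree.
\item[(F2)] For $a$ outside a discrete set the following holds for symmetric $2$-tensors on $X$ \cite{LM}. If the only harmonic tensor which is $O(x^{-5-a})$ is zero, then for every $S=O(x^{a'-2})$ with $a'<a$ there is $\zeta=O(x^a)$ with $\Delta\zeta=S$.
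\end{itemize}

Following an idea used for ALE spaces by Biquard--Hein \cite{BH}, we rescale $X$ along the gradient of a function with constant Laplacian. Define $u(x)$ by $u(1)=1$ and $u'=2\xi/D$, where
\[
\xi=\frac{4x^7-7x^4+3}{4x^3(x^3-1)}=x-\tfrac34x^{-2}+O(x^{-5}),\qquad 0\le\xi\le x .
\]
Then $u$ is smooth, $u\asymp x^2$ and $\Delta u=14$. Put
\[
V=\tfrac12\nabla u=\xi\pt_x,\qquad k=g_1-\tfrac12\nabla^2u,\qquad Z=\tfrac13k\diamond\vp_1=\vp_1-\tfrac13\cL_V\vp_1 .
\]
The tensor $k$ is trace-free, and $\Delta k=-\frac12\nabla^2\Delta u=0$. Its eigenvalues along $g_-$ and $g_+$ are $1-\xi/x$ and $1-\xi/x-\xi D'/(2D)$. Hence $k=\frac34x^{-3}\kappa+O(x^{-6})$ and $\nabla_{\nabla x}k=-3x^{-1}k+O(x^{-7})$. With \eqref{radial} this gives
\begin{equation}\label{phik}
\Delta(\phi(x)k)=\phi''k+\phi''S_1+\phi'S_2,\qquad S_1=O(x^{-6}),\quad S_2=O(x^{-7}),
\end{equation}
where $S_1=-x^{-3}k$ and $S_2=6x^{-1}k+2\nabla_{\nabla x}k$. Also
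\begin{equation}\label{LVZ}
\cL_VZ=\nabla_VZ+3Z-k\diamond Z=O(x^{-6}),\qquad |2u-Vu|\leq C .
\end{equation}
The last bound holds because $d(2u-Vu)=4k(V,\cdot)=O(x^{-2})$.

For $\lambda>0$ let $\Theta_\lambda$ be the flow of $V$ for time $-\log\lambda$, and set
\[
\vp_\lambda=\lambda^3\Theta_\lambda^*\vp_1,\qquad g_\lambda=\lambda^2\Theta_\lambda^*g_1,\qquad u_\lambda=\lambda^2\Theta_\lambda^*u,\qquad r_\lambda=\lambda\Theta_\lambda^*x\ \geq\lambda .
\]
Then $V=\frac12\nabla^{g_\lambda}u_\lambda$ for every $\lambda$. With norms taken in $g_\lambda$,
\begin{equation}\label{scale}
\pt_\lambda\vp_\lambda=3\lambda^2\Theta_\lambda^*Z,\quad
|\nabla^j\lambda\pt_\lambda g_\lambda|\leq C_j\lambda^3r_\lambda^{-3-j},\quad
|\nabla^j\lambda\pt_\lambda r_\lambda|\leq C_j\lambda^3r_\lambda^{-2-j},\quad
|\lambda\pt_\lambda u_\lambda|\leq C\lambda^2 .
\end{equation}
Throughout, $\chi:\bR\to[0,1]$ is a smooth function with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

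\section{Long time existence}\label{sec:lte}

\subsection{A criterion involving only the metric}
For a solution of \eqref{RHF} on a closed manifold put $\Lambda(t)=\sup_M(|\Rm|^2+|\nabla T|^2+|T|^4)^{1/2}$. We use three results from \cite[Lemma~4.4, Thms.~4.5, 5.1]{Dw}; see also \cite{Ch}. First, $\Lambda(t)\le2\Lambda(t_0)$ for $0\le t-t_0\le c/\Lambda(t_0)$. Second, a bound for $\Lambda$ gives universal bounds for all derivatives of $\Rm$ and $T$ away from the initial time. Third, $\Lambda(t)\geq c/(\tau-t)$ if $\tau<\infty$ is the maximal time.

\begin{theorem}\label{thm:lte}
There are universal constants $\varepsilon,\varepsilon_0>0$ and $C_0$ such that every solution of \eqref{RHF} on a closed manifold, defined on $[0,\tau)$, has the following properties.
\begin{enumerate}
\item If $e^{-\varepsilon}g(t_0)\leq g(t)\leq e^{\varepsilon}g(t_0)$ for $t\in[t_0,t_1]$, then $\Lambda(t)\leq C_0\Lambda(t_0)$ on $[t_0,t_1]$.
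\item $\Lambda(t)\leq C_0\Lambda(0)\exp\big(\varepsilon_0^{-1}\int_0^t\sup_M|\pt_tg|\big)$.
\item If $\tau<\infty$ is maximal, then $g(t)$ is not uniformly continuous on $[0,\tau)$, and \eqref{gap} holds.
\end{enumerate}
\end{theorem}
\begin{proof}
A solution with $\Lambda(t_0)=0$ is static, so we ignore this case. Suppose that (1) fails for all constants. Stop each counterexample when $\Lambda$ first reaches a large multiple of its initial value, and rescale. This gives solutions on $[-t_i,0]$ and points $p_i$ such that $\Lambda\leq1$, the value $1$ is attained at $(p_i,0)$, and $\Lambda(-t_i)\to0$. Moreover $e^{-\varepsilon_i}g_i(-t_i)\leq g_i(t)\leq e^{\varepsilon_i}g_i(-t_i)$ with $\varepsilon_i\to0$. The doubling estimate gives $t_i\to\infty$, so all derivatives of $\Rm$ and $T$ are uniformly bounded on $[-1,0]$.

Pull the solutions back to the unit ball of $\bR^7$ by the exponential map of $g_i(-t_i)$ at $p_i$. The curvature of that metric tends to zero, so by Rauch's theorem the pulled back metrics $g_i(t)$ converge to the Euclidean metric in $C^0$, uniformly in $t$. Their injectivity radii at the origin are therefore bounded below \cite{CGT}. In normal coordinates for $g_i(0)$, a subsequence of the flows converges smoothly near the origin for $t\in[-1,0]$. The limit metric is independent of $t$ and has the Euclidean distance function, so it is flat. Hence
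\[
0=\tr\pt_tg=-2R-8|T|^2=-8|T|^2 .
\]
Thus $\Rm$ and $T$ vanish identically in the limit, which contradicts the normalization at $(p_i,0)$.

For (2), divide $[0,t]$ into at most $1+\varepsilon^{-1}\int_0^t\sup|\pt_tg|$ intervals on each of which this integral is at most $\varepsilon$. Apply (1) on each of them and take $\varepsilon_0=\varepsilon/\log C_0$. Finally, (3) follows from (1), (2) and $\Lambda(t)\geq c/(\tau-t)$.
\end{proof}

\subsection{A singular solution with zero curvature}
\begin{proposition}\label{prop:flat}
On $\bR^7/(2\pi\mathbb Z)^7$ there is a solution of \eqref{RHF} for $t<\frac12$ with $\Rm\equiv0$ and $|T|^2=(1-2t)^{-1}$.
\end{proposition}
\begin{proof}
Let $e^j=(1-2t)^{1/2}dx^j$ for $j\leq6$ and $e^7=(1-2t)^{-1}dx^7$. Put
\[
\Omega=\exp(\mathrm{i}x^1)\,(e^1+\mathrm{i}e^2)\wedge(e^3+\mathrm{i}e^4)\wedge(e^5+\mathrm{i}e^6),\qquad \vp=e^{127}+e^{347}+e^{567}+\operatorname{Re}\Omega .
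\]
The induced metric $\sum(e^j)^2$ is flat. We have $\nabla\vp=-dx^1\otimes\operatorname{Im}\Omega$, and the contraction of $\psi$ with the vector dual to $e^7$ is $\pm\operatorname{Im}\Omega$. So $T=\pm dx^1\otimes e^7$, which is parallel, and
\[
3T^tT-|T|^2g=(1-2t)^{-1}(3e^7\otimes e^7-g).
\]
The eigenvalues of this tensor are the logarithmic time derivatives of the $e^j$. This is \eqref{RHF}.
\end{proof}

\section{Singularities with bounded torsion}\label{sec:sing}

\begin{theorem}\label{thm:main}
Let $M^7$ be a closed manifold with a $\G$-structure $\vp_*$, let $m\geq1$ be an integer and let $a_1,a_2\in\bR$. There is a smooth solution $\vp(t)$ of \eqref{flow} on a finite interval $[0,\tau)$, homotopic to $\vp_*$ through $\G$-structures, such that for $t$ close to $\tau$
\[
\sup_M(|T|+|R|)\leq C,\qquad \sup_M(|\Ric|+|\nabla T|)\leq\frac C{\tau-t},\qquad
C^{-1}\leq(\tau-t)^{2m}\sup_M|\Rm|\leq C .
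\]
For suitable base points, $(M,(\tau-t)^{-3m}\vp(t))$ converges smoothly in the pointed sense to $(X,\vp_1)$ as $t\nearrow\tau$. In particular this holds for \eqref{RHF}.
\end{theorem}

Take $a_1=a_2=0$, so that $\pt_tg=-2\Ric$, and multiply by flat tori. This gives the following.

\begin{corollary}\label{cor:RF}
For all $n\geq7$ and $m\geq1$ there is a Ricci flow on a closed $n$-manifold with bounded scalar curvature and $\sup|\Rm|\asymp(\tau-t)^{-2m}$. For $n=7$ the manifold can be any closed spin manifold, for instance $S^7$.
\end{corollary}

\begin{remark}
If $T$ and $R$ stay bounded up to a singular time, then $\limsup(\tau-t)^2\sup_{[0,t]}\Lambda>0$ by \cite[Thm.~5.3]{Ch}; see \cite{Wa} for the Ricci flow. The case $m=1$ shows that this exponent is optimal.
\end{remark}

The proof of Theorem~\ref{thm:main} is completed in \S\ref{sec:proof}. In this section we construct an approximate solution on $X$.

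\subsection{A Hardy inequality and a correction term}
\begin{lemma}\label{lem:hardy}
Let $0<\beta<\frac12$. If $\alpha\in H^1_{\rm loc}$ is a $p$-form on $(X,g_1)$ with $x^{-\beta}\alpha\in L^2$, then
\[
\int x^{-2\beta}|\alpha|^2\leq C_\beta\int x^{2-2\beta}\left(|d\alpha|^2+|d^*\alpha|^2\right).
\]
\end{lemma}
\begin{proof}
Using the Hodge star we may assume $p\leq3$. For compactly supported $\alpha$ and a vector field $Y$, Cartan's formula for $\langle\cL_Y\alpha,\alpha\rangle$ gives
\[
\int\tfrac12(\Div Y)|\alpha|^2-\nabla_iY_j\langle\iota_i\alpha,\iota_j\alpha\rangle
=-\int\langle\iota_Yd\alpha,\alpha\rangle+\langle\iota_Y\alpha,d^*\alpha\rangle .
\]
Take $Y=\phi V$ with $\phi=(1+x/L)^{-2\beta}$ and $L\geq1$. Then $\nabla Y=\phi(g_1-k-2\beta'n\otimes n)$, where $n$ is the unit radial vector and $\beta'=\beta\xi/(x+L)\in[0,\beta]$. So the integrand on the left is at least $\phi(\frac12-\beta-Cx^{-3})|\alpha|^2$. Hence there are $C$ and a compact set $K$, both independent of $L$, with
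\begin{equation}\label{hardyK}
\int\phi|\alpha|^2\leq C\int\phi\,x^2(|d\alpha|^2+|d^*\alpha|^2)+C\int_K|\alpha|^2 .
\end{equation}
By cutting off, this holds for all $\alpha$ as in the statement. If $\alpha$ is closed and co-closed, letting $L\to\infty$ gives $\alpha\in L^2$, so $\alpha=0$ by (F1).

If the lemma were false, there would be forms $\alpha_i$ for which its left side is $1$ and the integral on its right tends to $0$. By G\aa rding's inequality and Rellich's theorem a subsequence converges in $L^2_{\rm loc}$ to a closed and co-closed form $\alpha$ with $x^{-\beta}\alpha\in L^2$. It is nonzero by \eqref{hardyK} with $L=1$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:corr}
There are $c_*\in\bR$ and a smooth $3$-form $\zeta=O(x^{-4})$ on $X$ with $\Delta\big((\frac12x^2+c_*x)Z+\zeta\big)=Z$.
\end{lemma}
\begin{proof}
We solve the corresponding equation for $k$ and then apply $S\mapsto\frac13S\diamond\vp_1$. Choose $a\in(-2,-1)$ outside the discrete set in (F2). A harmonic symmetric tensor which is $O(x^{-5-a})$ gives a harmonic $3$-form decaying faster than $x^{-3}$. This form is closed and co-closed by integration by parts, so it vanishes by Lemma~\ref{lem:hardy} with $\beta$ close to $\frac12$. Hence there is $\zeta_0=O(x^a)$ with $\Delta\zeta_0=-S_1-xS_2=O(x^{-6})$. By \eqref{phik}, $\Delta(\frac12x^2k+\zeta_0)=k$. After averaging, $\zeta_0$ is $G$-invariant.

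On the cone, the metric, $x^{-3}\kappa$ and $x^{-7}\vartheta$ are harmonic. Indeed the second is a multiple of the leading term of $k$, and the third is $\frac15\nabla^2x^{-5}$. So the Laplacian of the cone acts on the coefficients of $g_1,\kappa,\vartheta$ by
\[
\phi\mapsto\phi''+6x^{-1}\phi'+cx^{-2}\phi,\qquad c=0,\ 6,\ -14,
\]
with indicial roots $\{0,-5\}$, $\{-2,-3\}$ and $\{2,-7\}$ respectively. The metric $g_1$ differs from the cone by $O(x^{-3})$ and $a-5<-6$. So the coefficients of $\zeta_0$ satisfy these Euler equations with right hand sides $O(x^{-6})$. It follows that $\zeta_0=(c_1x^{-2}+c_2x^{-3})\kappa+O(x^{-4})=c_*xk+c_3k+O(x^{-4})$. We discard the harmonic term $c_3k$.
\end{proof}

\subsection{The approximate solution}
From now on the singular time is $0$, and $t\in[-\sigma_0,0)$ with $\sigma_0$ small. Constants may depend on $m$, $a_1$, $a_2$ and $(M,\vp_*)$, but not on $\sigma_0$. Put
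\[
\sigma=-t,\qquad \lambda=\sigma^m,\qquad r=r_{\lambda(t)},\qquad \rho=(r^2+\sigma)^{1/2},\qquad \theta=\rho^{2m}/r,\qquad \omega_0=\rho^{4m-2}\theta .
\]
Since $r\geq\sigma^m$, we have $\theta\leq C$ where $r\leq8$. Norms and derivatives refer to $g_{\lambda(t)}$. By \eqref{scale},
\begin{equation}\label{slow}
|\nabla^j\pt_tg_\lambda|\leq C_j\sigma^{3m-1}r^{-3-j}\leq C_jr^{-2-j},\qquad
|\nabla^j\pt_tr|\leq C_j\sigma^{3m-1}r^{-2-j}\leq C_jr^{-1-j}.
\end{equation}
For a small fixed $c_0$, attach to each point $(p,t)$ the cylinder $B_t(p,c_0r)\times\big([t-c_0^2r^2,t]\cap[-\sigma_0,0)\big)$, where $r=r(p,t)$. By \eqref{slow}, these cylinders and their doubles have uniformly bounded geometry after parabolic rescaling by $r$. On each of them $r$ and $\rho$ vary by a bounded factor. Let $|w|_j(p,t)$ be the sum over $i\leq j$ of the scale invariant parabolic $C^{1/2}$ norms of $r^i\nabla^iw$ on the cylinder.

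Let $b=\pt_t(\lambda^3)$, $Z_t=\Theta_\lambda^*Z$ and $\zeta_t=\Theta_\lambda^*\zeta$, so that $\pt_t\vp_\lambda=bZ_t$. Both $\lambda^3$ and $\lambda b$ are monomials in $t$. Therefore
\[
v(r,t)=\sum_{j\geq0}\pt_t^j(\lambda^3)\frac{r^{2j}}{(2j)!}+c_*\sum_{j\geq0}\pt_t^j(\lambda b)\frac{r^{2j+1}}{(2j+1)!}
\]
is a polynomial solution of $v_t=v_{rr}$. Define
\[
w_0=(v-\lambda^3)Z_t+b\lambda^2\zeta_t,\qquad E=\pt_t(\vp_\lambda+w_0)-\Delta w_0 .
\]

\begin{proposition}\label{prop:approx}
Where $r\leq5$ we have $|w_0|_2\leq C\omega_0$ and $|E|_0\leq Cr^{-2}\omega_0^2=C\rho^{12m-4}r^{-4}$.
\end{proposition}
\begin{proof}
Write $v=\lambda^3+b(\frac12r^2+c_*\lambda r)+v_2$. The even and odd parts of $v$ are parabolically homogeneous of degrees $6m$ and $8m-1$. Those of $v_2$ are divisible by $r^4$ and $r^3$. Since $\rho^{2m}\leq Cr$,
\[
|\pt_r^j(v-\lambda^3)|\leq C_jr^{2-j}\rho^{6m-2},\qquad |\pt_r^jv_2|\leq C_jr^{4-j}\rho^{6m-4}.
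\]
By scaling and \eqref{LVZ},
\[
|Z_t|\leq Cr^{-3},\quad |\pt_tZ_t|\leq C\sigma^{3m-1}r^{-6},\quad |b\lambda^2\zeta_t|\leq C\sigma^{6m-1}r^{-4},\quad |\pt_t(b\lambda^2\zeta_t)|\leq C\sigma^{6m-2}r^{-4}.
\]
This gives $|w_0|\leq C\rho^{6m-2}r^{-1}=C\omega_0$. By Lemma~\ref{lem:corr} and \eqref{phik},
\[
\Delta w_0=bZ_t+(\pt_r^2v_2)Z_t+E',\qquad |E'|\leq C\lambda^3\left(r^{-6}|\pt_r^2v_2|+r^{-7}|\pt_rv_2|\right).
\]
As $\pt_r^2v_2=v_t-b$, the main terms cancel and
\[
E=v_r(\pt_tr)Z_t+(v-\lambda^3)\pt_tZ_t+\pt_t(b\lambda^2\zeta_t)-E' .
\]
Using \eqref{slow} and $\sigma\leq\rho^2$, each term is bounded by $C\rho^{12m-4}r^{-4}$.

A spatial derivative multiplies any of these bounds by $Cr^{-1}$. A time derivative multiplies the bounds for $Z_t$ and for the polynomial factors by $Cr^{-2}$. In the remaining factors it lowers the power of $\sigma$ by one. That power is at least $3m-1\geq2$, so the final bound is again multiplied by at most $Cr^{-2}$. The H\"older estimates follow.
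\end{proof}

\section{The linearized flow}\label{sec:linear}

For $\gamma\in(3,\frac{13}4)$ put $N=(2m-1)(2+\gamma)$ and
\[
\omega=\rho^{4m-2}\theta^\gamma=\rho^N(\rho/r)^\gamma,\qquad \omega_1=\rho^{-2}(\rho/r)^{1/4}\,\omega .
\]
These are the weights for solutions and for sources. Where $r\leq8$ they satisfy
\begin{equation}\label{weights}
r^2\omega_1\leq\omega\leq C\omega_0\leq C\rho^2,\qquad \frac{\omega_0^2}{r^2}=\rho^{4m-4}\theta^4\leq C\omega_1,\qquad
\frac{\omega_0\,\omega}{r^2\omega_1}=\theta^{11/4}\rho^{(2m-1)/4}\leq C\rho^{1/4}.
\end{equation}

\begin{proposition}\label{prop:linear}
There are $\gamma\in(3,\frac{13}4)$, $L$ and $C$ such that the following holds for all small $\sigma_0$. To each $3$-form $\eta$ on $X\times[-\sigma_0,0)$ supported in $\{r\leq2\}$ with $\|\eta\|:=\sup|\eta|_0/\omega_1<\infty$, one can assign linearly a solution of $\pt_th-\Delta h=\eta$ such that
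\[
h(-\sigma_0)=0\ \text{ on }\{r\geq2L\sqrt{\sigma_0}\},\qquad |h|_2+r^2|\pt_th|_0\leq C\|\eta\|\,\omega\ \text{ on }\{r\leq5\}.
\]
\end{proposition}

We first study the operator which appears in self-similar variables.

\subsection{A spectral gap}\label{sec:gap}
In this subsection $0<\mu\leq\frac12$, the metric is $g_\mu$, $r=r_\mu$ and $f=u_\mu/4$. Thus $\nabla f=\frac12V$, $f\asymp r^2$, $\Delta f=\frac72$ and $|\nabla^2f|\leq C$. Let $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(e^{-f}\mathrm{vol})$, and let $\delta=d^*+\iota_{\nabla f}$ be the adjoint of $d$. Put
\[
A=d\delta+\delta d=-\Delta+\tfrac12\cL_V,\qquad a(\alpha)=\|d\alpha\|^2+\|\delta\alpha\|^2,\qquad
\cE(\alpha)=a(\alpha)+\|\alpha\|^2,\qquad \|\alpha\|_A=\|(A+1)\alpha\| .
\]
Since the metric is complete, $A$ is essentially self-adjoint. By the Bochner formula, $A$ is the weighted rough Laplacian plus a symmetric endomorphism bounded by $C(1+r^{-2})$. So the domain of $\cE$ is the weighted space $H^1$, which by \eqref{scale} does not depend on $\mu$ as a topological vector space.

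\begin{lemma}\label{lem:gauss}
For $0<\beta<\frac12$ and $\alpha\in H^1$ of pure degree, $\|r^{-\beta}\alpha\|^2+\|r\alpha\|^2\leq C_\beta\cE(\alpha)$, uniformly in $\mu$.
\end{lemma}
\begin{proof}
For $\chi(r)\alpha$ use Lemma~\ref{lem:hardy}, which is scale invariant, and the fact that $f$ and $\nabla f$ are bounded on $\{r\leq2\}$. Let $\phi=(1-\chi(r))|\alpha|$. On its support the curvature is bounded and $|\nabla f|\geq cr$. So $\|\nabla\phi\|^2\leq C\cE(\alpha)$ by the Bochner formula. Integration by parts gives $\|\phi\nabla f\|^2\leq4\|\nabla\phi\|^2+7\|\phi\|^2$, and the lemma follows.
\end{proof}

In particular $H^1$ embeds compactly in $L^2$, so $A$ has discrete spectrum $0\le\nu_1(\mu)\leq\nu_2(\mu)\leq\cdots$ on $3$-forms. Let a dot denote $\mu\pt_\mu$. The derivative of the inner product is $(B\,\cdot,\cdot)$ for a symmetric bundle endomorphism $B$.

\begin{lemma}\label{lem:gap}
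We have $\|B\alpha\|\leq C\mu^{1/4}\cE(\alpha)^{1/2}$ and $|\dot a(\alpha)|\leq C\mu^{1/4}\|\alpha\|_A^2$. There is a closed discrete set $\Sigma\subset\bR$ such that, for $\nu\notin\Sigma$, the distance from $\nu$ to $\{\nu_j(\mu)\}$ is bounded below as $\mu\to0$.
\end{lemma}
\begin{proof}
By \eqref{scale}, $|B|\leq C(\mu^3r^{-3}+\mu^2)\leq C\mu^{1/4}(r^{-1/4}+1)$. So the first bound follows from Lemma~\ref{lem:gauss}. The forms $a$ and $(\cdot,\cdot)$ on $H^1$ are $C^1$ in $\mu$, by \eqref{scale} and the same lemma. Differentiating $(\delta\alpha,\alpha')=(\alpha,d\alpha')$ gives $\dot\delta=\delta B-B\delta$, and so
\[
\dot a(\alpha)=(Bd\alpha,d\alpha)-(B\delta\alpha,\delta\alpha)+2(B\alpha,d\delta\alpha).
\]
Since $d\delta\alpha\perp\delta d\alpha$, each of $\cE(\alpha)$, $\cE(d\alpha)$, $\cE(\delta\alpha)$ and $\|d\delta\alpha\|^2$ is at most $\|\alpha\|_A^2$. This proves the second bound.

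By first order perturbation theory, $\nu_j$ is locally Lipschitz, and almost everywhere $\dot\nu_j=\dot a(e)-\nu_j(Be,e)$ for some unit eigenform $e$. Hence $z_j=(1+\nu_j)^{-1}$ satisfies $|\dot z_j|\leq C\mu^{1/4}$, with $C$ independent of $j$. So the sequence $(z_j(\mu))_j$ converges uniformly in $j$ as $\mu\to0$. Its limit $(z_j(0))_j$ is a uniform limit of null sequences, hence a null sequence. Take $\Sigma=\{z_j(0)^{-1}-1:z_j(0)>0\}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:linear}}
Fix $\gamma$ such that $\nu=(3+N)/2\notin\Sigma$, and let $\beta=\frac72-\gamma$. For compactly supported smooth initial data, let $h$ be the solution which is bounded on compact time intervals. We have to choose these data. Put $s=-\log\sigma$, $s_0=-\log\sigma_0$ and $\mu=\lambda/\sqrt\sigma=e^{-(m-1/2)s}$. Since $g_\lambda=\sigma\Theta_{\sqrt\sigma}^*g_\mu$, the substitution
\[
h=\sigma^{(3+N)/2}\Theta_{\sqrt\sigma}^*H,\qquad \eta=\sigma^{(1+N)/2}\Theta_{\sqrt\sigma}^*F
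\]
turns the equation into
\[
\pt_sH+(A-\nu)H=F,
\]
where $A$ is the operator of \S\ref{sec:gap} for $\mu=\mu(s)$. We have $|F|\leq C\|\eta\|(r_\mu^{-\gamma-1/4}+r_\mu^{N-2})$ and $\gamma+\frac14<\frac72$. Hence $\Phi:=\sup_s\|F(s)\|\leq C\|\eta\|$.

\medskip\noindent
\textbf{Step 1: a monotone quantity.} Let $q_s(\alpha)=a(\alpha)-\nu\|\alpha\|^2$ and $q(s)=q_s(H(s))$. By Lemma~\ref{lem:gap}, $\|H\|_A\leq C\|(A-\nu)H\|$ for small $\sigma_0$, and
\[
q'\leq-2\|(A-\nu)H\|^2+2((A-\nu)H,F)+C\mu^{1/4}\|H\|_A^2 .
\]
(For smooth $\eta$ all derivatives of $H$ grow at most polynomially, which justifies the computation. The general case follows by mollifying $\eta$.) Thus for small $\sigma_0$
\begin{equation}\label{lyap}
q'\leq-c\|H\|_A^2+C\Phi^2\leq-c'|q|+C\Phi^2 .
\end{equation}
Suppose that $q(s_0)\leq0\leq q(s_1)$ for some $s_1\geq s_0+1$. By \eqref{lyap}, $q$ is strictly decreasing wherever $|q|$ exceeds a fixed multiple of $\Phi^2$. So $|q|\leq C\Phi^2$ on $[s_0,s_1]$. Integrating \eqref{lyap}, the integral of $\|H\|_A^2$ over any unit subinterval is at most $C\Phi^2$. As $|\frac d{ds}\|H\|^2|\leq C(\|H\|_A^2+\Phi^2)$, we get $\|H\|\leq C\Phi$, and then
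\begin{equation}\label{energy}
\cE(H(s))=q(s)+(\nu+1)\|H(s)\|^2\leq C\Phi^2\qquad\text{on }[s_0,s_1].
\end{equation}

\noindent
\textbf{Step 2: the initial data.} Let $U_s$ be the span of the eigenforms with eigenvalue less than $\nu$, and let $\Pi_s$ be the orthogonal projection to it. The dimension of $U_s$ is finite and, by the gap, independent of $s\geq s_0$. For $e\in U_{s_0}$ put $H(s_0)=\chi_Le$, where $\chi_L=\chi(r_\mu/L)$. Then
\[
q(s_0)=q_{s_0}(e)-((1-\chi_L^2)e,(A-\nu)e)+\||\nabla\chi_L|e\|^2\leq(-c+CL^{-1})\|e\|^2,
\]
because $\|r_\mu e\|\leq C\|e\|$ by Lemma~\ref{lem:gauss}. Fix $L$ so large that $q(s_0)\leq-\frac c2\|e\|^2$.

For $s_1\geq s_0+1$, the map $e\mapsto\Pi_{s_1}H(s_1)$ is an affine map between spaces of equal dimension. If it vanishes at $e$, then $q(s_1)\geq0$, so Step 1 gives \eqref{energy} and $\|e\|\leq C\Phi$. Applied with $F=0$, this shows that the linear part of the map is injective. So the map has a zero. Letting $s_1\to\infty$ along a subsequence, we obtain $e$ with $\|e\|\leq C\Phi$ for which \eqref{energy} holds on $[s_0,\infty)$.

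If $F=0$ and $e\neq0$, then $q\to-\infty$ by \eqref{lyap}. So there is only one $e$ for which $\cE(H)$ stays bounded, and it depends linearly on $\eta$.

\medskip\noindent
\textbf{Step 3: pointwise bounds.} Normalize $\|\eta\|=1$. Lemma~\ref{lem:gauss} gives $\|r_\mu^{-\beta}A^je\|\leq C_j$ for all $j$. Elliptic estimates on balls of radius $c_0r_\mu$ then give $|\nabla^je|\leq C_jr_\mu^{-\gamma-j}$ where $r_\mu\leq2L$. In the original variables this says that $|\nabla^jh(-\sigma_0)|\leq C_j\omega r^{-j}$.

Fix $L'\geq2L$, to be chosen below, and consider a point with $r\leq L'\sqrt\sigma$. On its doubled cylinder $\sigma$ varies by a bounded factor and $f$ is bounded. By \eqref{energy} and Lemma~\ref{lem:gauss}, the root mean square of $h$ on each time slice of this cylinder is at most
\[
C\sigma^{N/2}(r/\sqrt\sigma)^{\beta-7/2}\leq C\omega .
\]
Since $r^2\omega_1\leq\omega$, local parabolic estimates give $|h|\leq C\omega$ on $\{r\leq L'\sqrt\sigma\}$.

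On $\{r\geq L'\sqrt\sigma\}$ the form $h$ vanishes initially. There the Bochner formula and \eqref{slow} give, in the weak sense,
\[
(\pt_t-\Delta-Cr^{-2})|h|\leq|\eta|\leq Cr^{N-2}.
\]
Let $\Psi=r^N-K\sigma r^{N-2}$. Since $|\nabla r|\leq1$ and $|\Delta r|+|\pt_tr|\leq C/r$, there is $C_1$ independent of $K$ and $L'$ with
\[
(\pt_t-\Delta-Cr^{-2})\Psi\geq(K-C_1-C_1K\sigma r^{-2})\,r^{N-2}.
\]
Take $K=C_1+2$, and $L'$ so large that the right side is at least $r^{N-2}$ and $\Psi\geq\frac12r^N$. As $h$ is bounded on compact time intervals and $\Psi\to\infty$ at infinity, the maximum principle gives $|h|\leq C\Psi\leq C\omega$ in this region too. The Schauder estimates on the cylinders complete the proof.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{The background structure}
Fix a small $\lambda_*>0$ and embed $U=\{r_{\lambda_*}\leq8\}\cong S^3\times D^4$ in a ball of $M$, preserving orientations. Over $U$, the $\G$-structures inducing the given orientation are maps to $\mathrm{GL}^+(7,\bR)/\G\simeq\mathbb{RP}^7$. This space is connected and has $\pi_3=0$. So after a homotopy we may assume $\vp_*=\vp_{\lambda_*}$ on $U$.

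Let $\chi_*=\chi(r_{\lambda_*}-5)$, extended by zero to $M$. For $\lambda=\lambda(t)\leq\lambda_*$ define on $M$
\[
\bar\vp(t)=\chi_*\vp_\lambda+(1-\chi_*)\vp_*,\qquad r=\chi_*r_\lambda+8(1-\chi_*).
\]
By \eqref{scale}, if $\lambda_*$ is small then $\bar\vp(t)$ is a $\G$-structure, and $(\bar\vp,r)=(\vp_\lambda,r_\lambda)$ on $\{r\leq5\}$. For each $c>0$, the spatial derivatives of $\bar\vp$, $r$ and their first two time derivatives are bounded on $\{r\geq c\}$. We define weights and local norms on $M$ as before, using the metric $\bar g(t)$ of $\bar\vp(t)$.

Let $\cY$ and $\cX$ be the Banach spaces of $3$-forms on $M\times[-\sigma_0,0)$ with norms
\[
\|\eta\|_\cY=\sup\omega_1^{-1}|\eta|_0,\qquad \|h\|_\cX=\sup\omega^{-1}\left(|h|_2+r^2|\pt_th|_0\right),
\]
where elements of $\cX$ are required to vanish on $\{r\geq2L\sqrt{\sigma_0}\}$ at $t=-\sigma_0$. Then
\begin{equation}\label{interp}
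|h|_1\leq C\min\{1,\sqrt{\sigma_0}/r\}\,\omega\,\|h\|_\cX .
\end{equation}
Indeed, if $r/\sqrt{\sigma_0}$ is large, the rescaled cylinder has height at most $\sigma_0/r^2$ and $h$ vanishes on its bottom. So \eqref{interp} is the usual interpolation inequality for parabolic H\"older norms.

\begin{lemma}\label{lem:inverse}
For small $\sigma_0$, $\pt_t-\Delta$ has a right inverse $\mathcal G:\cY\to\cX$ whose norm is bounded independently of $\sigma_0$.
\end{lemma}
\begin{proof}
Let $h_1$ be given by Proposition~\ref{prop:linear} for the source $\chi(r)\eta$. Choose a family of metrics on $M$ with uniformly bounded geometry and time derivative which equals $\bar g(t)$ on $\{r\geq\frac14\}$. Let $h_2$ solve the heat equation of this family with source $(1-\chi(r))\eta$ and zero initial data. By the Schauder estimates, $h=\chi(r/2)h_1+(1-\chi(2r))h_2$ satisfies $\|h\|_\cX\leq C\|\eta\|_\cY$.

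The error $(\pt_t-\Delta)h-\eta$ is of first order in $h_1$ and $h_2$. It is supported in $\{\frac12\leq r\leq4\}$, where both vanish initially. As in \eqref{interp}, its norm in $\cY$ is at most $C\sqrt{\sigma_0}\|\eta\|_\cY$. A Neumann series removes it.
\end{proof}

\subsection{The fixed point}
We solve $\pt_t\vp=P(\vp)+\cL_W\vp$, where $W$ is defined using the background $\bar\vp(t)$. By Lemma~\ref{lem:lin}, for $\vp=\bar\vp+w$ this reads
\begin{equation}\label{weq}
\pt_tw-\Delta w=P(\bar\vp)-\pt_t\bar\vp+\mathcal Bw+\cN(w).
\end{equation}
Here $P(\bar\vp)$ and the coefficients of the first order operator $\mathcal B$ are bounded with their derivatives and are supported in $\{r\geq5\}$. The operator $P(\vp)+\cL_W\vp$ is linear in $\nabla^2\vp$ and in the curvature of $\bar g$, and quadratic in $\nabla\vp$, with coefficients depending smoothly on $\vp$. So $\cN(w)$ is a sum of terms $r^{i+j-2}c_{ij}(w)*\nabla^iw*\nabla^jw$ with $i+j\leq2$, whose coefficients are uniformly smooth on the rescaled cylinders. Hence, as long as $|w|_1$ and $|w'|_1$ are small,
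\begin{equation}\label{quad}
r^2|\cN(w)-\cN(w')|_0\leq C(|w|_1+|w'|_1)|w-w'|_2+C(|w|_2+|w'|_2)|w-w'|_1 .
\end{equation}

Let $\ell$ be small, $\sigma_0\leq\ell^2$ and $w_\ell=\chi(r/\ell)w_0$. Then $|w_\ell|_2\leq C\omega_0$ with $C$ independent of $\ell$, and $|w_\ell|_2=0$ where $r\geq3\ell$. The form $w=w_\ell+h$ solves \eqref{weq} if
\begin{equation}\label{fix}
h=\mathcal G\big(-E_\ell+\mathcal Bh+\cN(w_\ell+h)\big),\qquad E_\ell=\pt_t(\bar\vp+w_\ell)-\Delta w_\ell-P(\bar\vp).
\end{equation}
On $\{r\leq\ell\}$ we have $E_\ell=E$. On $\{r\geq\ell/2\}$ both $|E_\ell|_0$ and $1/\omega_1$ are bounded in terms of $\ell$. So by Proposition~\ref{prop:approx}, \eqref{weights} and \eqref{quad}, the right side of \eqref{fix} at $h=0$ has norm at most some $K/2$. Here $K\geq1$ depends on $\ell$ but not on $\sigma_0$.

Let $\|h\|_\cX,\|h'\|_\cX\leq K$. By \eqref{weights} and \eqref{interp}, $|w_\ell+h|_1\leq C\ell^2+CK\sqrt{\sigma_0}$, and likewise for $h'$. Then \eqref{quad}, \eqref{interp} and the last inequality in \eqref{weights} give
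\begin{align*}
\|\cN(w_\ell+h)-\cN(w_\ell+h')\|_\cY
&\leq C\sup\Big[\rho^{1/4}\big(\mathbf 1_{\{r\leq3\ell\}}+K\min\{1,\sqrt{\sigma_0}/r\}\big)\Big]\,\|h-h'\|_\cX\\
&\leq C\big(\ell^{1/4}+K\sigma_0^{1/8}\big)\|h-h'\|_\cX .
\end{align*}
Also $\|\mathcal B(h-h')\|_\cY\leq C\sqrt{\sigma_0}\|h-h'\|_\cX$. These constants $C$ do not depend on $\ell$. Choose first $\ell$ and then $\sigma_0$ small. The right side of \eqref{fix} then has Lipschitz constant at most $\frac12$ on the ball of radius $K$ in $\cX$, so it has a fixed point there.

We obtain a solution $w$ of \eqref{weq} which is uniformly small and satisfies $|w|_2\leq C\omega_0$. From now on constants may depend on $\ell$ and $\sigma_0$. The system is strictly parabolic, so $w$ is smooth for $t>-\sigma_0$. The $j$th spatial derivative of $P(\bar\vp)-\pt_t\bar\vp$ has local H\"older norm at most $C_j\omega_0r^{-2-j}$. So differentiating \eqref{weq} and using the interior Schauder estimates gives
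\begin{equation}\label{final}
|\nabla^jw|\leq C_j\omega_0r^{-j}\qquad\text{for all }j\text{ and }t\geq-\sigma_0/2 .
\end{equation}
Pull $\vp=\bar\vp+w$ back by the flow of $-W$ and translate time. This gives a smooth solution of \eqref{flow} with $\tau=\sigma_0/2$, homotopic to $\vp_*$. The remaining assertions are invariant under diffeomorphisms, so we check them for $\vp$.

\subsection{Torsion and curvature}
By \eqref{final}, the torsion, the curvature and their derivatives are bounded on $\{r\geq c\}$ for each $c>0$. On $\{r\leq5\}$ the background is torsion-free and Ricci-flat, so
\[
|T|\leq C\frac{\omega_0}r=C\rho^{2m-2}\theta^2\leq C,\qquad
|\Ric|+|\nabla T|+|\Rm-\Rm_{\bar g}|\leq C\frac{\omega_0}{r^2}=C\frac{\theta^3}{\rho^2}\leq\frac C\sigma .
\]
The supremum of $|\Rm_{\bar g}|$ is comparable to $\lambda^{-2}=\sigma^{-2m}$, which is much larger than $\sigma^{-1}$. This proves the two-sided bound for $\Rm$. The pointed convergence to $(X,\vp_1)$ follows from \eqref{final}, because $\omega_0\leq C\rho^2\to0$ where $r/\lambda$ is bounded.

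It remains to bound $R$. Since $\pt_tg=-2\Ric+2Q+\cL_Wg$, the operator $\mathcal H=\pt_t-\Delta_g-W\cdot\nabla$ satisfies
\[
\mathcal HR=2|\Ric|^2-2\Delta_g\tr Q+2\Div\Div Q-2\langle Q,\Ric\rangle .
\]
By \eqref{final}, on $\{r\leq5\}$ we have
\[
|\mathcal HR|\leq C\omega_0^2r^{-4}\leq C\big(\sigma^{6m-2}r^{-6}+r^{12m-10}\big)\leq C(\lambda r^{-3}+1).
\]
By \eqref{radial}, $\Delta_{g_1}x^{-1}=-4x^{-3}-2x^{-6}$, so $\Delta_{\bar g}(\lambda/r)\leq-4\lambda r^{-3}$. Replacing $\Delta_{\bar g}$ by $\Delta_g+W\cdot\nabla$ changes this by at most $C\omega_0\lambda r^{-3}$. This is less than $\lambda r^{-3}$ when $r\leq r_1$ and $\sigma\le r_1^2$, for a small $r_1$. Moreover
\[
|\pt_t(\lambda/r)|\leq\frac{C\lambda}{\sigma r}\leq\lambda r^{-3}+C'\lambda\sigma^{-3/2}\leq\lambda r^{-3}+C'\sigma^{-1/2}.
\]
Hence the bounded function $\Psi=\lambda/r-2(C'+1)\sqrt\sigma$ satisfies $\mathcal H\Psi\geq\lambda r^{-3}+1$ on $\{r\leq r_1,\ \sigma\le r_1^2\}$. On the parabolic boundary of this region $R$ is bounded. The maximum principle gives $|R|\leq C_1\Psi+C_2$ there, which completes the proof of Theorem~\ref{thm:main}.\qed

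\section{Questions for future}\label{sec:questions}

In our examples the integral of $\vp$ over the zero section tends to zero. This cannot happen along the Laplacian flow, which preserves the cohomology class of $\vp$. So Theorem~\ref{thm:main} does not answer the question of Lotay--Wei for that flow.

\begin{question}
Can one of the other Bryant--Salamon manifolds, $\Lambda^2_-S^4$ or $\Lambda^2_-\mathbb{CP}^2$, shrink in finite time with bounded torsion along a Laplacian flow on a closed manifold?
\end{question}

\begin{question}
Is there a closed Ricci flow of dimension five or six with bounded scalar curvature and a finite time singularity?
\end{question}

\begin{thebibliography}{BGGG}
\small
\bibitem[BH]{BH} O. Biquard, H.-J. Hein, \emph{The renormalized volume of a 4-dimensional Ricci-flat ALE space}, J. Differential Geom. 123 (2023).
\bibitem[BGGG]{BGGG} A. Brandhuber, J. Gomis, S. Gubser, S. Gukov, \emph{Gauge theory at large $N$ and new $\G$ holonomy metrics}, Nuclear Phys. B 611 (2001).
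\bibitem[BS]{BS} R. Bryant, S. Salamon, \emph{On the construction of some complete metrics with exceptional holonomy}, Duke Math. J. 58 (1989).
\bibitem[CGT]{CGT} J. Cheeger, M. Gromov, M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982).
\bibitem[Ch]{Ch} G. Chen, \emph{Shi-type estimates and finite time singularities of flows of $\G$ structures}, arXiv:1703.08526.
\bibitem[dP+]{dP} M. del Pino, M. Musso, J. Wei, Q. Zhang, Y. Zhou, \emph{Type II finite time blow-up for the three dimensional energy critical heat equation}, preprint (2020).
\bibitem[Dw]{Dw} S. Dwivedi, \emph{Ricci-harmonic flow of $\G$ and Spin(7)-structures}, arXiv:2601.05210.
\bibitem[DS]{DS} S. Dwivedi, R. Singhal, \emph{Solutions and singularities of the Ricci-harmonic flow and Ricci-like flows of $\G$-structures}, arXiv:2601.16832.
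\bibitem[FHV]{FHV} S. Filippas, M. Herrero, J. Vel\'azquez, \emph{Fast blow-up mechanisms for sign-changing solutions of a semilinear parabolic equation with critical nonlinearity}, Proc. R. Soc. Lond. A 456 (2000).
\bibitem[HHM]{HHM} T. Hausel, E. Hunsicker, R. Mazzeo, \emph{Hodge cohomology of gravitational instantons}, Duke Math. J. 122 (2004).
\bibitem[HY]{HY} W. He, L. Yan, \emph{Pseudolocality of $\G$-Laplacian flow}, arXiv:2610.38408.
\bibitem[KMW]{KMW} B. Kotschwar, O. Munteanu, J. Wang, \emph{A local curvature estimate for the Ricci flow}, J. Funct. Anal. 271 (2016).
\bibitem[LM]{LM} R. Lockhart, R. McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa 12 (1985).
\bibitem[LW]{LW} J. Lotay, Y. Wei, \emph{Laplacian flow for closed $\G$ structures: Shi-type estimates, uniqueness and compactness}, Geom. Funct. Anal. 27 (2017).
\bibitem[OA1]{OA1} OpenAI, \emph{A closed Ricci flow with bounded scalar curvature and finite-time curvature blowup}, preprint (2026), github.com/openai/math.
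\bibitem[OA2]{OA2} OpenAI, \emph{Bounded scalar curvature and smooth extension of four-dimensional Ricci flow}, preprint (2026), github.com/openai/math.
\bibitem[Se]{Se} N. \v{S}e\v{s}um, \emph{Curvature tensor under the Ricci flow}, Amer. J. Math. 127 (2005).
\bibitem[St1]{St1} M. Stolarski, \emph{Curvature blow-up in doubly-warped product metrics evolving by Ricci flow}, arXiv:1905.00087.
\bibitem[St2]{St2} M. Stolarski, \emph{Closed Ricci flows with singularities modeled on asymptotically conical shrinkers}, arXiv:2202.03386.
\bibitem[Ve]{Ve} J. Vel\'azquez, \emph{Curvature blow-up in perturbations of minimal cones evolving by mean curvature flow}, Ann. Scuola Norm. Sup. Pisa 21 (1994).
\bibitem[Wa]{Wa} B. Wang, \emph{On the conditions to extend Ricci flow (II)}, Int. Math. Res. Not. (2012).
\end{thebibliography}
\end{document}
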